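\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\title{Stability and Convergence of the Volume Spectrum\\ under a Lower Ricci Curvature Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Under a lower Ricci curvature bound, the eigenvalues of the Laplacian are
continuous for measured Gromov--Hausdorff convergence, as Fukaya conjectured
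and Cheeger and Colding proved. The volume spectrum is Gromov's nonlinear
analogue of these eigenvalues. Its terms, the $p$-widths, are min--max values
of the area of hypersurfaces. We show that every $p$-width is continuous in
the same sense on compact $\RCD(K,N)$ spaces, whether or not the spaces
collapse. For two closed $n$-manifolds with a lower volume bound and at
Gromov--Hausdorff distance $\delta$, the $p$-widths differ by
$O\bigl(p^{1/n}(p^{1/n}\delta)^{1/(2n+14)}\bigr)$, uniformly in $p$. We also
show that the Weyl law of Liokumovich, Marques and Neves holds on every
compact noncollapsed $\RCD$ space of dimension at least two.
\end{abstract}

\section{Introduction}\label{sec:intro}

The eigenvalues of the Laplacian of a closed manifold are min--max values of
the Dirichlet energy over families of functions. Gromov \cite{Gr} observed
that replacing functions by hypersurfaces, and energy by area, gives a
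nonlinear spectrum $W_1\le W_2\le\cdots$. It is called the volume spectrum,
and $W_p$ is called the $p$-width. In dimension $n$ the widths grow like
$p^{1/n}$ \cite{Gr,Gu} and obey a Weyl law \cite{LMN}. They underlie the
proofs that closed manifolds of dimension $3$ to $7$ contain infinitely many
minimal hypersurfaces \cite{MN17,So}, and that these are dense for generic
metrics \cite{IMN}.

For the Laplacian, the dependence of the spectrum on the space is well
understood. Fukaya \cite{Fu} conjectured that each eigenvalue is continuous
under measured Gromov--Hausdorff convergence, given a lower bound on the Ricci
curvature and an upper bound on the dimension and the diameter. Cheeger and
Colding \cite{CC} proved this, and Gigli, Mondino and Savar\'e \cite{GMS}
extended it to $\RCD$ spaces, the metric measure spaces with a synthetic lower
Ricci bound and a linear heat flow. Weyl's law for the Laplacian also holds on
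noncollapsed $\RCD$ spaces \cite{AHT,ZZ}.

We ask whether the volume spectrum has these two properties. Spaces that are
close in the Gromov--Hausdorff sense can have different topologies and
dimensions, so a family of hypersurfaces cannot be moved from one to the other
by a diffeomorphism. We prove that both properties hold nevertheless, and we
give a rate of convergence in the absence of collapse.

\subsection{Setting and main results}

We work with compact $\RCD(K,N)$ spaces $X=(X,d,m)$, where $m$ is a probability
measure. A hypersurface is represented by the set it bounds, and its area by
the perimeter of that set with respect to $m$. Section~\ref{sec:setup} defines
the corresponding widths $\omega_p(X)$. A closed Riemannian manifold $M$ with
its normalized volume is such a space, and $W_p(M)=\vol(M)\,\omega_p(M)$.

Theorem~\ref{thm:cont} shows that if $X_i\to X$ in the measured
Gromov--Hausdorff sense, then
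\[
  \omega_p(X_i)\longrightarrow\omega_p(X)\qquad\text{for every }p.
\]
For closed $n$-manifolds with a lower volume bound, Theorem~\ref{thm:rate}
gives the estimate
\[
  |W_p(M)-W_p(M')|\le Cp^{1/n}\bigl(p^{1/n}d_{GH}(M,M')\bigr)^{1/(2n+14)}.
\]
Since $W_p$ has order $p^{1/n}$, the relative error is small as soon as the
distance is small compared with the wavelength $p^{-1/n}$. We do not claim that
the exponent is optimal. Theorem~\ref{thm:weyl} is the Weyl law on
noncollapsed $\RCD$ spaces, with the same constant as on smooth manifolds.

\subsection{Idea of the proofs}

We adapt the bracketing argument that Ageev and Aizenbud \cite{AA} use for
graph Laplacians on noisy point clouds. Their argument has three steps. An
error in the distances is absorbed by shifting the argument of a monotone
kernel, which brackets the perturbed operator between two unperturbed ones. The
bracket is shown to be narrow on the first eigenvectors, by a Lipschitz
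estimate. The min--max principle then compares the eigenvalues. They credit the
bracket, for the indicator kernel, to \cite{GSY}.

In our setting the monotone objects are the infimum and the supremum of a
function over a ball. Let $u$ be a function on $X$, transplanted to a nearby
space $Y$. Its values on a ball of radius $r$ in $Y$ lie between the infimum
and the supremum of $u$ on a ball of slightly larger radius in $X$. Inside this
bracket there is a function on $Y$ whose slope is at most the width of the
bracket divided by about $2r$. We bound the width only when $u$ is the
indicator of a set $E$ smoothed by the heat flow, and then the Ricci bound
supplies the Lipschitz estimate. The result is a set in $Y$ that is close to
$E$ and has almost no more perimeter (Section~\ref{sec:bracket}).

The third step needs a new argument, because the set in $Y$ does not depend
continuously on $E$, and sets cannot be averaged. We choose it as an almost
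minimizer of the perimeter plus a penalty for differing from $E$. Almost
minimizers of one such functional differ only on a set of small measure, and
any patchwork of them is again an almost minimizer, up to the area of the seams
inside that small set. This lets us interpolate between the choices over a
$p$-dimensional family (Section~\ref{sec:compare}). Seams at two scales make
the loss small compared with $p^{1/n}$, uniformly in $p$.

The bracket involves only balls of one small radius. It therefore also compares
spaces that are far apart but look alike at that radius. Comparing a singular
space with a flat torus in this way gives the Weyl law.

\subsection{Comparison with previous work}

The widths are continuous under uniform convergence of Riemannian metrics on a
fixed manifold \cite{IMN}. A lower Ricci bound does not give such convergence,
even when the limit is smooth. Under a lower Ricci bound, Glynn-Adey and
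Liokumovich \cite{GL} and Sabourau \cite{Sab} prove upper bounds for the
widths, which determine them at best up to a constant factor. We know of no
earlier proof of continuity under Gromov--Hausdorff convergence with a lower
Ricci bound, even for $p=1$. The Weyl law of \cite{LMN} is proved by cutting a
smooth manifold into finitely many almost Euclidean domains, and does not cover
spaces such as Ricci limits, whose singular set can be dense.

The closest results on $\RCD$ spaces concern other nonlinear quantities.
Ambrosio and Honda \cite{AH} use the heat flow to prove convergence of total
variations and of Cheeger constants, and Proposition~\ref{prop:transfer} is a
quantitative form of their approach. Ambrosio, Honda and Portegies \cite{AHP}
prove continuity of the Krasnoselskii eigenvalues of the Cheeger energy. These
are min--max values over functions, where no interpolation between sets is
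needed. Burago, Ivanov and Kurylev \cite{BIK} prove spectral stability for
averaging operators at a fixed scale.

Interpolation by cutting along small spheres goes back to Almgren and Pitts.
Dey \cite{Dey} uses it to pass from Allen--Cahn families to families of sets on
a fixed manifold, and Guth and Liokumovich \cite{GuL} study the related
parametric coarea inequality. Cut-and-paste arguments with minimizing sets are
applied to one-parameter families in \cite{CL}, and the penalized perimeter is
that of \cite{CE}. The sweepouts by polynomials and the Borsuk--Ulam lower
bound that we use are due to Gromov and Guth \cite{Gr,Gu}.

\subsection{Application to minimal hypersurfaces}

In dimensions $3$ to $7$, each $W_p(M)$ is the total area, with multiplicity,
of a family of closed embedded minimal hypersurfaces \cite{IMN}. Our results
identify the limits of these areas along degenerating sequences. For example,
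if $\operatorname{Ric}_{M_i}\ge n-1$ and $\vol(M_i)\to\vol(S^n)$, then
$M_i\to S^n$ by \cite{Co}, so $W_p(M_i)\to W_p(S^n)$ for every $p$. If $M_i$
collapses to a segment with limit density $h$, then
$W_p(M_i)/\vol(M_i)\to p\max h$. We do not study the convergence of the
hypersurfaces themselves.

\subsection{Organization of the paper}

Definitions and quoted facts are in Section~\ref{sec:setup}, and the theorems
are in Section~\ref{sec:results}. Section~\ref{sec:bracket} transfers a single
set, and Section~\ref{sec:compare} transfers a family.
Section~\ref{sec:cont} proves continuity, and Section~\ref{sec:nc} proves the
rate and the Weyl law. Appendix~\ref{app:def} checks that our widths agree with
the usual ones on manifolds.

\section{Setup}\label{sec:setup}

Fix $K\le0$, $1<N<\infty$ and $D>0$. Let $\mathcal R=\mathcal R(K,N,D)$ be the
class of compact $\RCD(K,N)$ spaces $(X,d,m)$ with $0<\diam X\le D$, where $m$
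is a probability measure of full support. These spaces are geodesic. Unless
stated otherwise, $C,c>0$ denote constants that depend only on $K,N,D$. Balls
$B(x,s)$ are open, and
\[
  V_X(s):=\sup_{x\in X}m(B(x,s)).
\]
A sequence $X_i$ converges to $X$ in the measured Gromov--Hausdorff sense if
and only if there are $\delta_i\to0$, metrics $d$ on $X_i\sqcup X$ extending
the given ones, and couplings $\pi_i$ of the two measures, such that the
Hausdorff distance between $X_i$ and $X$ is less than $\delta_i$ and
$\pi_i(d>\delta_i)\le\delta_i$.

Write $\lip f(x):=\limsup_{x'\to x}|f(x')-f(x)|/d(x,x')$. The total variation
$\TV(f)$ is the infimum of $\liminf\int\lip f_k\,dm$ over Lipschitz functions
$f_k\to f$ in $L^1$, and the perimeter of a Borel set is $P(E):=\TV(\chi_E)$.
By \cite{Mi}, $\TV$ is lower semicontinuous in $L^1$, the coarea formula
$\TV(f)=\int P(\{f>a\})\,da$ holds, and the sets of perimeter at most a given
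constant form a compact subset of $L^1$. Also $P(E^c)=P(E)$, and
\begin{equation}\label{eq:submod}
  P(E\triangle E')\le P(E\cup E')+P(E\cap E')\le P(E)+P(E').
\end{equation}

\begin{definition}\label{def:width}
Let $\Sigma$ be a double cover of a finite simplicial complex $\bar\Sigma$,
with involution $\xi\mapsto-\xi$, whose class
$\lambda\in H^1(\bar\Sigma;\mathbb Z_2)$ satisfies $\lambda^p\ne0$. A
\emph{$p$-sweepout} of $X$ is a family of Borel sets $E(\xi)\subset X$,
$\xi\in\Sigma$, continuous in $L^1$, with $E(-\xi)=E(\xi)^c$ up to null sets.
The \emph{$p$-width} is
\[
  \omega_p(X):=\inf_{E}\ \sup_{\xi}P(E(\xi)),
\]
where the infimum is over all such $\Sigma$ and all $p$-sweepouts. If $m$ is
the normalized Hausdorff measure $\mathcal H^n/\mathcal H^n(X)$, we set
$W_p(X):=\mathcal H^n(X)\,\omega_p(X)$.
\end{definition}

Restriction to the $p$-skeleton is injective on $H^p$, so we may assume that
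$\dim\Sigma=p$. Since $\lambda^p\neq0$, every odd continuous map
$\Sigma\to\R^p$ has a zero.

For a ball $b=B(x,s)$ with $s>0$ and a Borel set $S$, define the \emph{cost} of
$b$ in $S$ by
\[
  c(b;S):=\limsup_{\eps\downarrow0}\eps^{-1}
  m\bigl(S\cap B(x,s+\eps)\setminus B(x,s)\bigr).
\]
We use the following facts about $X\in\mathcal R$.
\begin{enumerate}
\item[(G1)] The measure is doubling, points and spheres are null, and for
$0<\eps\le s/2$,
\[
  P(b)\le c(b;X)\le(1+C\eps/s)\,\eps^{-1}m\bigl(B(x,s)\setminus B(x,s-\eps)\bigr).
\]
In particular $c(b;X)\le Cm(b)/s$. This is the Bishop--Gromov inequality
\cite[Theorem~2.3]{St}.
\item[(G2)] For a point $q$, a compact set $A$ and $t\in[\frac12,1]$, the points
$\gamma(t)$ of the geodesics $\gamma:[0,1]\to X$ from $q$ to $A$ form a set of
measure at least $c\,m(A)$ \cite{St}. Each point is joined to almost every
point by a unique geodesic \cite{RS}.
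\item[(G3)] For Lipschitz $f$, $|\nabla f|=\lip f$ almost everywhere \cite{Ch}.
For every $x$, $\Delta\,d(x,\cdot)^2\le C$ in the weak sense \cite{Gi}.
\item[(G4)] The heat semigroup satisfies
$\lip H_tf\le e^{-Kt}H_t(\lip f)$ \cite{Sav}. For $t\le1$ its kernel satisfies
\cite{JLZ}
\[
  \lip k_t(\cdot,z)(x)\le\frac{C}{\sqrt t\;m(B(z,\sqrt t))}\,e^{-d(x,z)^2/(Ct)}.
\]
\item[(G5)] At almost every point the measured tangent space is a Euclidean
space \cite{MoN}. Either these spaces all have dimension at least two, or $X$
is a segment or a circle and $m=h\,dx$, with $h$ continuous and positive away
from the endpoints \cite{KL}. In the second case we call $X$ one-dimensional.
\end{enumerate}
A \emph{noncollapsed} space of dimension $n$ is a compact $\RCD(K,n)$ space whose
measure is a multiple of $\mathcal H^n$. It satisfies $V_X(s)\le C_0s^n$, where
$C_0$ depends only on $n,K,D$ and a lower bound for $\mathcal H^n(X)$. For every
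$\theta>0$ it is covered, up to a null set, by countably many Borel sets that
are $(1+\theta)$-bi-Lipschitz to subsets of $\R^n$ \cite{DG,MoN}.

\section{Main Results}\label{sec:results}

\subsection{Continuity of the widths}

\begin{theorem}\label{thm:cont}
Let $X_i,X\in\mathcal R(K,N,D)$, and assume that $X_i\to X$ in the measured
Gromov--Hausdorff sense. Then $\omega_p(X_i)\to\omega_p(X)$ for every $p\ge1$.
If $X$ is one-dimensional with density $h$, then $\omega_p(X)$ equals
\begin{equation}\label{eq:oneD}
  \Omega_p:=\begin{cases}
    p\max h+\min h&\text{if $X$ is a circle and $p$ is odd},\\
    p\max h&\text{otherwise}.
  \end{cases}
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:rate}
Let $M,M'$ be closed connected Riemannian manifolds of dimension $n\ge2$, with
Ricci curvature at least $K$, diameter at most $D$ and volume at least $v_0>0$.
Then, for every $p\ge1$,
\[
  |W_p(M)-W_p(M')|\le C\,p^{1/n}\bigl(p^{1/n}d_{GH}(M,M')\bigr)^{1/(2n+14)}.
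\]
Here $C$ depends only on $n,K,D$ and $v_0$.
\end{theorem}

\subsection{The Weyl law}

Liokumovich, Marques and Neves \cite{LMN} prove that there is $a_n>0$ such that
$p^{-1/n}W_p(M)\to a_n\vol(M)^{(n-1)/n}$ for every closed Riemannian
$n$-manifold $M$. We use their theorem only for flat tori.

\begin{theorem}\label{thm:weyl}
Every noncollapsed space $X$ of dimension $n\ge2$ satisfies
\[
  \lim_{p\to\infty}p^{-1/n}\,W_p(X)=a_n\,\mathcal H^n(X)^{(n-1)/n}.
\]
\end{theorem}

\section{The Bracketing Construction}\label{sec:bracket}

In this section $X,Y\in\mathcal R$. Definition~\ref{def:match} describes the
closeness that we need, which concerns balls of a single radius.
Lemma~\ref{lem:bracket} finds a function of small slope inside a bracket, and
Lemma~\ref{lem:heat} bounds the width of the bracket.
Proposition~\ref{prop:transfer} combines them to move one set from $X$ to $Y$.

\begin{definition}\label{def:match}
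Let $r>0$, $0<\eta\le1$ and $\zeta\ge0$. An \emph{$(r,\eta,\zeta)$-matching from
$X$ to $Y$} consists of a coupling $\pi$ of $m_X$ and $m_Y$ and a Borel map
$\Phi:Y\to X$ such that
\begin{equation}\label{eq:match}
  \Phi\bigl(B(y,r)\bigr)\subset B\bigl(x,(1+\eta)r\bigr)
\end{equation}
for all $(x,y)$ outside a Borel set of $\pi$-measure at most $\zeta$.
\end{definition}

Suppose that $X$ and $Y$ lie at Hausdorff distance less than $\delta$ in a
common space, and that a coupling satisfies $\pi(d>\rho)\le\zeta$. Choose a
Borel map $\Phi$ that moves points by less than $\delta$. By the triangle
inequality, for $r\ge\rho+\delta$,
\begin{equation}\label{eq:ghmatch}
  \text{there are }\bigl(r,(\rho+\delta)/r,\zeta\bigr)\text{-matchings in both directions.}
\end{equation}

\subsection{The penalized perimeter}

Fix a coupling $\pi$ and $\Lambda\ge0$. For a Borel set $E\subset X$ and a Borel
function $g:Y\to[0,1]$, define
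\[
  F_E(g):=\TV(g)+\Lambda\int|g(y)-\chi_E(x)|\,d\pi(x,y),
\]
and write $F_E(A):=F_E(\chi_A)$. The integrand equals $g+\chi_E-2g\chi_E$, so the
penalty is affine in $g$. By the coarea formula,
$F_E(g)=\int_0^1F_E(\{g>a\})\,da$. Hence $F_E$ has the same infimum over
functions as over sets. We call $e_E(A):=F_E(A)-\inf F_E\ge0$ the \emph{excess}
of $A$. The definition and \eqref{eq:submod} give
\begin{gather}
  F_{E^c}(A^c)=F_E(A),\qquad
  |F_E(A)-F_{E'}(A)|\le\Lambda\,m_X(E\triangle E'),\label{eq:Fsym}\\
  e_E(A\cup A')+e_E(A\cap A')\le e_E(A)+e_E(A').\label{eq:Fsub}
\end{gather}

\subsection{The bracket and its width}

\begin{lemma}\label{lem:bracket}
Let $f:Y\to[0,1]$ and $0<r'<r$. Let $f^-(y)$ and $f^+(y)$ be the infimum and the
supremum of $f$ on $B(y,r)$. There is a Lipschitz function $g$ on $Y$ with
\[
  f^-\le g\le f^+,\qquad \lip g\le\frac{f^+-f^-}{2r'}.
\]
\end{lemma}

\begin{proof}
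For $a\in(0,1)$ let $s_a:=d(\cdot,\{f>a\})-d(\cdot,\{f\le a\})$. Since $Y$ is
geodesic, $s_a$ is $1$-Lipschitz, or identically $\pm\infty$ if one of the two
sets is empty. Let $\phi$ equal $1$ on $[-\infty,-r']$ and $0$ on $[r',\infty]$,
and be affine in between. Set $g:=\int_0^1\phi(s_a)\,da$.

Fix $y$. If $a<f^-(y)$, then $s_a(y)\le-r$, so $\phi(s_a)=1$ on $B(y,r-r')$. If
$a>f^+(y)$, then $\phi(s_a)=0$ on that ball in the same way. The remaining
values of $a$ form an interval of length $f^+(y)-f^-(y)$, and for each of them
$\phi(s_a)$ takes values in $[0,1]$ and is $1/(2r')$-Lipschitz. Both claims
follow.
\end{proof}

\begin{lemma}\label{lem:heat}
Let $f$ be Lipschitz on $X$, let $0<r\le\sqrt t\le1$, and set $u:=H_tf$. There is
a Borel function $G\ge0$ such that $|u(x')-u(x)|\le G(x)\,d(x,x')$ whenever
$d(x,x')<2r$, and
\[
  \int G\,dm\le\Bigl(1+Ct+C\frac r{\sqrt t}\Bigr)\int\lip f\,dm,
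  \qquad
  \|u-f\|_{L^1}\le C\sqrt t\int\lip f\,dm.
\]
\end{lemma}

\begin{proof}
Let $G(x):=e^{-Kt}\sup_{B(x,2r)}H_t(\lip f)$. The first claim follows by
integrating the first bound of (G4) along a geodesic. The second bound of (G4)
and the doubling property give, for every $z$,
\[
  \int\sup_{x'\in B(x,2r)}k_t(x',z)\,dm(x)\le1+Cr/\sqrt t,
\]
which yields the estimate for $\int G$. They also give
$\lip H_s\psi\le C/\sqrt s$ whenever $|\psi|\le1$ and $s\le1$. Therefore
\[
  \int\psi\,(u-f)\,dm=-\int_0^t\!\!\int\langle\nabla H_s\psi,\nabla f\rangle\,dm\,ds
  \le C\sqrt t\int\lip f\,dm.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:transfer}
Let $(\pi,\Phi)$ be an $(r,\eta,\zeta)$-matching from $X$ to $Y$, and let
$1\le\Lambda\le1/r$. Then every Borel set $E\subset X$ satisfies
\[
  \inf F_E\le\bigl(1+C\eta+C\sqrt{\Lambda r}\bigr)P(E)+2\zeta/r.
\]
\end{proposition}

\begin{proof}
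Let $f:X\to[0,1]$ be Lipschitz and set $t:=r/\Lambda$, so that
$r\le\sqrt t\le1$. Take $u$ and $G$ from Lemma~\ref{lem:heat}, and apply
Lemma~\ref{lem:bracket} to $\tilde u:=u\circ\Phi$ with $r':=r/(1+\eta)$. If
$(x,y)$ satisfies \eqref{eq:match}, we obtain the bracket
\[
  u(x)-(1+\eta)rG(x)\le\tilde u^-(y)\le g(y)\le\tilde u^+(y)\le u(x)+(1+\eta)rG(x).
\]
For such pairs, $\lip g(y)\le(1+\eta)^2G(x)$ and $|g(y)-u(x)|\le2rG(x)$. For all
pairs, $\lip g(y)\le1/r$ and $|g(y)-u(x)|\le1$. Integrating against $\pi$,
\[
  F_E(g)\le\bigl((1+\eta)^2+2\Lambda r\bigr)\int G\,dm_X
  +\Lambda\|u-f\|_{L^1}+\Lambda\|f-\chi_E\|_{L^1}+\zeta\Bigl(\frac1r+\Lambda\Bigr).
\]
We have $r/\sqrt t=\Lambda\sqrt t=\sqrt{\Lambda r}$ and
$t\le\Lambda r\le\sqrt{\Lambda r}$. Insert the bounds of Lemma~\ref{lem:heat},
and let $f\to\chi_E$ in $L^1$ with $\int\lip f\to P(E)$.
\end{proof}

\section{Comparison of Widths}\label{sec:compare}

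In this section we pass from single sets to sweepouts. Lemma~\ref{lem:patch}
bounds the excess of a patchwork, and Proposition~\ref{prop:round} uses it to
select almost minimizers continuously. Corollary~\ref{cor:compare} is the
resulting inequality between widths.

\subsection{Patching almost minimizers}

A finite family $\mathcal B$ of balls divides $Y$ into \emph{atoms}, the nonempty
sets obtained by choosing $b$ or $b^c$ for each $b\in\mathcal B$ and
intersecting. A set is a \emph{patchwork of $A_0,\dots,A_k$ along $\mathcal B$}
if it agrees on each atom with one of the $A_j$.

\begin{lemma}\label{lem:patch}
Let $A$ be a patchwork of $A_0,\dots,A_k$ along $\mathcal B$, and let
$S\supset\bigcup_jA_j\setminus\bigcap_jA_j$. Then, for every $E$,
\[
  e_E(A)\le e_E(A_0)+\sum_{j=0}^ke_E(A_j)+4\sum_{b\in\mathcal B}c(b;S).
\]
\end{lemma}

\begin{proof}
Fix $\eps>0$. For $b=B(y,s)\in\mathcal B$ let
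$\phi_b:=\min\{1,(s+\eps-d(y,\cdot))_+/\eps\}$. Choosing $\phi_b$ or $1-\phi_b$
for each $b$ and multiplying gives $2^{|\mathcal B|}$ functions with sum $1$.
By the product rule, their slopes add up to at most $2\sum_b\lip\phi_b$. Label
each of them by an index $j$ such that $A=A_j$ on the corresponding
intersection, and let $\psi_j$ be the sum of those labelled $j$. Define
\[
  g:=\sum_j\psi_j\chi_{A_j},\qquad g_j:=(1-\psi_j)\chi_{A_j}+\psi_j\chi_{A_0}.
\]
Then $g+\sum_jg_j=\chi_{A_0}+\sum_j\chi_{A_j}$. Both sides have $k+2$ terms and
the penalty is affine, so their penalties have the same sum.

For Lipschitz $f_0,\dots,f_k$, the identity $\sum_j\psi_j=1$ gives
\begin{align*}
  \lip\Bigl(\sum_j\psi_jf_j\Bigr)&\le\sum_j\psi_j\lip f_j+\sum_j|f_j-f_0|\lip\psi_j,\\
  \lip\bigl((1-\psi_j)f_j+\psi_jf_0\bigr)&\le(1-\psi_j)\lip f_j+\psi_j\lip f_0+|f_j-f_0|\lip\psi_j.
\end{align*}
Add these inequalities, integrate, and let $f_j\to\chi_{A_j}$ with
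$\int\lip f_j\to P(A_j)$. Since $|\chi_{A_j}-\chi_{A_0}|\le\chi_S$, we get
\[
  F_E(g)+\sum_jF_E(g_j)\le F_E(A_0)+\sum_jF_E(A_j)+4\sum_b\int_S\lip\phi_b\,dm.
\]
Now use $F_E(g_j)\ge\inf F_E$ and let $\eps\to0$. Spheres are null, so
$g\to\chi_A$ in $L^1$ and $\limsup\int_S\lip\phi_b\le c(b;S)$. Lower
semicontinuity finishes the proof.
\end{proof}

\subsection{Continuous selection}

We call $(\ell,\kappa)$ \emph{admissible} for $Y$ if $\ell,\kappa>0$ and
$V_Y(s)\le\kappa s$ for all $s\le2\ell$. By (G1), every ball of radius at most
$2\ell$ then has cost at most $C\kappa$.

\begin{proposition}\label{prop:round}
Let $\Lambda,w>0$, and let $E$ be a $p$-sweepout of $X$ with
$\inf F_{E(\xi)}\le w$ for all $\xi$. If $(\ell,\kappa)$ is admissible for $Y$
and $L\ge\ell$, then
\[
  \omega_p(Y)\le w+C\Bigl(\frac1L+p\kappa+\frac{w\,V_Y(L)}{\Lambda\kappa\ell^2}\Bigr).
\]
\end{proposition}

\begin{proof}
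We construct a sweepout $A(\xi)$ of $Y$ on the same complex $\Sigma$, which we
take to be $p$-dimensional.

\emph{The vertices.} The edgewise subdivisions of $\bar\Sigma$ \cite{EG} have
mesh tending to zero, and their closed vertex stars have at most $J$ vertices,
with $J$ independent of the subdivision. Fix $\eps>0$ with $6J\eps\le w$. Lift
to $\Sigma$ a subdivision so fine that
$\Lambda\,m_X(E(\xi)\triangle E(\xi'))\le\eps$ whenever $\xi,\xi'$ lie in one
closed vertex star. For each vertex $v$ choose $A_v\subset Y$ with
$e_{E(v)}(A_v)\le\eps$ and $A_{-v}=A_v^c$, as \eqref{eq:Fsym} allows. Again by
\eqref{eq:Fsym},
\begin{equation}\label{eq:star}
  e_{E(\xi)}(A_v)\le3\eps\qquad\text{if $\xi$ and $v$ lie in one closed vertex star.}
\end{equation}
For a face $\sigma$, let $A_\sigma^+$ and $A_\sigma^-$ be the union and the
intersection of the $A_v$, over the vertices $v$ of all faces that contain
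$\sigma$. Set $S_\sigma:=A_\sigma^+\setminus A_\sigma^-$. Then
$S_{-\sigma}=S_\sigma$, and $S_{\sigma'}\subset S_\sigma$ if
$\sigma\subset\sigma'$. For $\xi\in\sigma$, \eqref{eq:Fsub} and \eqref{eq:star}
give $e_{E(\xi)}(A^\pm_\sigma)\le3J\eps$. The penalties of $A_\sigma^+$ and
$A_\sigma^-$ add up to at least $\Lambda\,m(S_\sigma)$, so
\begin{equation}\label{eq:slab}
  m(S_\sigma)\le(2w+6J\eps)/\Lambda\le3w/\Lambda.
\end{equation}

\emph{The seams.} Let $\{z_i\}$ be a maximal $L$-separated set in $Y$, let
$U_i:=B(z_i,L)$, and let $\{y_j\}$ be a maximal $\ell$-separated set. Let $I_i$
be the set of $j$ for which $B(y_j,\ell)$ meets $U_i$. For $j\in I_i$ we have
$B(y_j,2\ell)\subset B(z_i,4L)$. By doubling, the balls $B(z_i,4L)$ have
overlap at most $C$, and so do the balls $B(y_j,2\ell)$.

Call $i$ \emph{heavy} for $\sigma$ if $m(S_\sigma\cap B(z_i,4L))>\kappa\ell$, and
\emph{light} otherwise. For $j\in I_i$ we choose a ball $b_{\sigma ij}$ with
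centre $y_j$ and radius in $[\ell,2\ell)$. If $i$ is heavy, the radius is
$\ell$. If $i$ is light, we require
\[
  c(b_{\sigma ij};S_\sigma)\le m\bigl(S_\sigma\cap B(y_j,2\ell)\bigr)/\ell.
\]
Such a radius exists because the integral of the derivative of the monotone
function $s\mapsto m(S_\sigma\cap B(y_j,s))$ is at most its increment. For
light $i$ it follows that
\begin{equation}\label{eq:light}
  \sum_{j\in I_i}c(b_{\sigma ij};S_\sigma)\le C\kappa.
\end{equation}

Define an increasing family $R_\sigma(s)$, $0\le s\le1$, from $\emptyset$ to $Y$
as follows. For each $i$ in turn, and for each $j\in I_i$ in turn, add the
intersection of $U_i$ with a ball about $y_j$ that grows from radius $0$ to
$b_{\sigma ij}$. The family is continuous in $L^1$ by (G1). When the index $i$
is finished, the set is $U_1\cup\dots\cup U_i$. So each $R_\sigma(s)$ is a union
of atoms of a family consisting of all the $U_i$, the balls $b_{\sigma ij}$ for
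one \emph{active} index $i$, and one \emph{growing} ball of radius less than
$2\ell$. We make the same choices for $\sigma$ and $-\sigma$.

\emph{The extension.} Set $A(v):=A_v$ at the vertices. Suppose that $A$ is
defined on the boundary of a face $\sigma$ with barycentre $o$. Choose a vertex
$v$ of $\sigma$, and use $-v$ for $-\sigma$. For $\xi\in\partial\sigma$ and
$0\le s\le1$, set
\[
  A\bigl((1-s)\xi+so\bigr):=\bigl(A_v\cap R_\sigma(s)\bigr)\cup\bigl(A(\xi)\setminus R_\sigma(s)\bigr).
\]
At $s=0$ this is $A(\xi)$, and at $s=1$ it is $A_v$ for every $\xi$. By
induction on the dimension we obtain a continuous family with
$A(-\xi)=A(\xi)^c$, that is, a $p$-sweepout of $Y$.

\emph{The perimeter.} Let $\xi$ lie in the interior of a face $\sigma$. Unwinding
the induction gives faces $\sigma_1\subset\dots\subset\sigma_k=\sigma$, with
$k\le p$, and one set $R_{\sigma_a}(s_a)$ for each. The set $A(\xi)$ is a
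patchwork of the $A_v$, $v\in\sigma$, along the family $\mathcal B$ of all balls
that describe these $k$ sets. We apply Lemma~\ref{lem:patch} with $S=S_\sigma$,
which is contained in every $S_{\sigma_a}$. A ball that occurs for several
faces is counted once.

The balls $U_i$ have total cost at most $C\sum_im(U_i)/L\le C/L$. The growing
balls have total cost at most $Cp\kappa$. By \eqref{eq:light}, so do the balls
of the light active indices. An index that is heavy for some $\sigma_a$ is heavy
for $\sigma_1$, and by \eqref{eq:slab} there are at most $Cw/(\Lambda\kappa\ell)$
such indices. The balls of a heavy index $i$ are $B(y_j,\ell)$, $j\in I_i$,
whatever the face, and their total cost is at most
$Cm(B(z_i,4L))/\ell\le CV_Y(L)/\ell$. With \eqref{eq:star}, we conclude that
\[
  P(A(\xi))\le F_{E(\xi)}(A(\xi))
  \le w+3(p+2)\eps+C\Bigl(\frac1L+p\kappa+\frac{w\,V_Y(L)}{\Lambda\kappa\ell^2}\Bigr).
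\]
Let $\eps\to0$.
\end{proof}

Propositions~\ref{prop:transfer} and~\ref{prop:round}, applied to sweepouts that
almost realize $\omega_p(X)$, give the following.

\begin{corollary}\label{cor:compare}
Suppose that there is an $(r,\eta,\zeta)$-matching from $X$ to $Y$. Let
$1\le\Lambda\le1/r$, let $(\ell,\kappa)$ be admissible for $Y$, and let
$L\ge\ell$. Then
\[
  \omega_p(Y)\le
  \Bigl(1+\frac{CV_Y(L)}{\Lambda\kappa\ell^2}\Bigr)
  \Bigl(\bigl(1+C\eta+C\sqrt{\Lambda r}\bigr)\omega_p(X)+\frac{2\zeta}r\Bigr)
  +C\Bigl(\frac1L+p\kappa\Bigr).
\]
\end{corollary}

\subsection{Sweepouts by polynomials}\label{subsec:poly}

Let $\rho:Y\to\R$ be a Borel function whose level sets are null. As $Q$ ranges
over the unit sphere $S^p$ of real polynomials of degree at most $p$, the sets
$\{Q(\rho)>0\}$ form a $p$-sweepout, because $Q(\rho)\neq0$ almost everywhere.
Up to complement and null sets, each of them is the symmetric difference of at
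most $p$ sets of the form $\{\rho<a\}$.

\begin{lemma}\label{lem:upper}
If $(\ell,\kappa)$ is admissible for $Y$, then $\omega_p(Y)\le C(1/\ell+p\kappa)$.
\end{lemma}

\begin{proof}
Let $\{y_j\}$ be a maximal $\ell$-separated set, and let
$\rho(y):=j+d(y,y_j)/\ell$ for the first $j$ with $y\in B(y_j,\ell)$. Each set
$\{Q(\rho)>0\}$ is a patchwork of $\emptyset$ and $Y$ along the balls
$B(y_j,\ell)$ and at most $p$ smaller balls. Apply Lemma~\ref{lem:patch} with
$\Lambda=0$ and $S=Y$, and bound the costs by (G1).
\end{proof}

\section{Continuity of the Widths}\label{sec:cont}

In this section we prove Theorem~\ref{thm:cont}. Let $\delta_i$ and $\pi_i$
realize the convergence $X_i\to X$ as in Section~\ref{sec:setup}. If $X$ is not
one-dimensional, Lemma~\ref{lem:thin} makes the term $p\kappa$ in
Corollary~\ref{cor:compare} small. If $X$ is one-dimensional, this term is not
small, and we compute the limit directly.

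\subsection{Limits of dimension at least two}

\begin{lemma}\label{lem:thin}
Let $Y\in\mathcal R$. If $\ell\le\diam Y$, then $(\ell,CV_Y(\ell)/\ell)$ is
admissible for $Y$. If $Y$ is not one-dimensional, then $V_Y(\ell)/\ell\to0$ as
$\ell\to0$.
\end{lemma}

\begin{proof}
Let $q,y\in Y$ and $0<s\le R:=d(q,y)$. Let $\Gamma(q,y,s)$ be the union of the
geodesics from $q$ to $\bar B(y,s)$. Their points at time $t$ lie in
$\{|d(q,\cdot)-tR|\le s\}$. These annuli are disjoint for the times
$t=1-3js/R\ge\frac12$, $j=0,1,\dots$, and there are at least $R/(6s)$ such times.
By (G2),
\begin{equation}\label{eq:fan}
  m\bigl(\Gamma(q,y,s)\bigr)\ge c\,(R/s)\,m(B(y,s)).
\end{equation}
If $\ell\le\diam Y$, every $y$ has a point $q$ at distance $\ell/2$. For
$s\le\ell/2$ we have $\Gamma(q,y,s)\subset B(y,2\ell)$, so \eqref{eq:fan} and
doubling give $V_Y(s)/s\le CV_Y(\ell)/\ell$. For $\ell/2\le s\le2\ell$ doubling
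alone gives this.

Now suppose that $s_k\to0$, $y_k\to y$ and $\inf_km(B(y_k,s_k))/s_k>0$. By (G2)
there is $q\ne y$ joined to $y$ by a unique geodesic $\gamma$. The sets
$\Gamma(q,y_k,s_k)$ eventually lie in any given neighbourhood of $\gamma$, so
$m(\gamma)>0$ by \eqref{eq:fan}. Since $m$ is doubling, $\gamma$ has density one
at some point where the tangent space is Euclidean. Every blow-up of $\gamma$
there lies in a line, so the tangent space has dimension one. By (G5), $Y$ is
one-dimensional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont} when $X$ is not one-dimensional]
Fix $\eps\in(0,1)$ and set $\kappa:=\eps/p$. For each fixed $\ell$ and large $i$,
we have $V_{X_i}(\ell)\le V_X(2\ell)+\delta_i$. By Lemma~\ref{lem:thin} there is
therefore $\ell\le1$ such that $(\ell,\kappa)$ is admissible for $X$ and for all
$X_i$ with $i$ large. In particular $\omega_p(X)<\infty$, by
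Lemma~\ref{lem:upper}. Set $L:=1/\eps$, $\Lambda:=1/(\eps\kappa\ell^2)$ and
$r:=\eps^2/\Lambda$. By \eqref{eq:ghmatch} there are
$(r,2\delta_i/r,\delta_i)$-matchings in both directions for large $i$. Since
$V\le1$, Corollary~\ref{cor:compare} gives, for large $i$,
\[
  \omega_p(X_i)\le(1+C\eps)\,\omega_p(X)+C\eps,\qquad
  \omega_p(X)\le(1+C\eps)\,\omega_p(X_i)+C\eps.
\]
Let $i\to\infty$ and then $\eps\to0$.
\end{proof}

\subsection{One-dimensional limits}

Let $X$ be $[0,T]$ or $\R/T\mathbb Z$, with density $h$. We show that
$\omega_p(X_i)\to\Omega_p$ for every sequence $X_i\to X$ in $\mathcal R$. The
constant sequence then gives $\omega_p(X)=\Omega_p$, which completes the proof of
Theorem~\ref{thm:cont}. The perimeter of a set in $X$ is the sum of $h$ over its
essential boundary points, other than the endpoints of the segment.

We say that $E_i\subset X_i$ converges to $E\subset X$ if
$\int|\chi_{E_i}-\chi_E|\,d\pi_i\to0$. The next lemma is known \cite{AH}.

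\begin{lemma}\label{lem:lsc}
If $\sup_iP(E_i)<\infty$, then a subsequence of $E_i$ converges to a set $E$ with
$P(E)\le\liminf_iP(E_i)$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:transfer} from $X_i$ to $X$, with
$r=\delta_i^{1/2}$ and $\Lambda=\delta_i^{-1/4}$. It gives $A_i\subset X$ with
$P(A_i)\le P(E_i)+o(1)$ and $\int|\chi_{E_i}-\chi_{A_i}|\,d\pi_i\to0$. Now use
compactness and lower semicontinuity in $X$.
\end{proof}

\begin{lemma}\label{lem:lower}
We have $\liminf_i\omega_p(X_i)\ge\Omega_p$.
\end{lemma}

\begin{proof}
Fix $\eps>0$ and disjoint open arcs $I_1,\dots,I_p\subset X$ on which
$h>\max h-\eps$. For a $p$-sweepout $E$ of $X_i$, the map
$\xi\mapsto\bigl(\pi_i(E(\xi)\times I_j)-m(I_j)/2\bigr)_{j\le p}$ is odd and
continuous, so it has a zero. Hence there are $E_i\subset X_i$ with
$P(E_i)\le\omega_p(X_i)+\eps$ and $\pi_i(E_i\times I_j)=m(I_j)/2$ for all $j$. We
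may assume that the lower limit is finite. By Lemma~\ref{lem:lsc}, some
$E\subset X$ with $P(E)\le\liminf\omega_p(X_i)+\eps$ contains half of the measure
of each $I_j$. So $E$ has a boundary point in each $I_j$. On the circle the
number of boundary points is even, so there is a further one if $p$ is odd. Thus
$P(E)\ge\Omega_p-p\eps$.
\end{proof}

\begin{lemma}\label{lem:segment}
If $X=[0,T]$, then $\limsup_i\omega_p(X_i)\le\Omega_p$.
\end{lemma}

\begin{proof}
Choose $a_i,b_i\in X_i$ converging to $0$ and to $T$. Let
$s_i\to s\in[T/4,T]$. In (G1), let $i\to\infty$ and then $\eps\to0$. This gives
\begin{equation}\label{eq:balls}
  \limsup P(B(a_i,s_i))\le h(s),\qquad \limsup P(B(b_i,s_i))\le h(T-s).
\end{equation}
Let $Z_i:=X_i\setminus B(b_i,T/2)$, which contains $B(a_i,T/4)$ for large $i$.
Define $\rho_i:=-d(b_i,\cdot)$ on $Z_i$ and $\rho_i:=d(a_i,\cdot)$ elsewhere. Up
to null sets, each sublevel set of $\rho_i$ is either the complement of a ball
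$B(b_i,s_i)$ with $s_i\ge T/2$, or a set $Z_i\cup B(a_i,s_i)$ with $s_i\ge T/4$.
Radii larger than $\diam X_i$ give perimeter zero, and $\diam X_i\to T$.

Sets of the first kind have perimeter at most $\max h+o(1)$, by
\eqref{eq:balls}. For the second kind, let $s_i\to s$ and set
$s':=\min\{s,T/2\}$. Then $Z_i\cap B(a_i,s_i)$ converges to $[0,s']$. By
\eqref{eq:submod}, \eqref{eq:balls} and Lemma~\ref{lem:lsc},
\[
  \limsup P\bigl(Z_i\cup B(a_i,s_i)\bigr)\le h(T/2)+h(s)-h(s')\le\max h.
\]
So all sublevel sets of $\rho_i$ have perimeter at most $\max h+o(1)$, uniformly.
By \eqref{eq:submod}, the sweepout of Section~\ref{subsec:poly} has perimeters at
most $p\max h+o(1)$.
\end{proof}

\begin{lemma}\label{lem:circle}
If $X=\R/T\mathbb Z$, then $\limsup_i\omega_p(X_i)\le\Omega_p$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $T$. Let $\theta:X_i\to X$ be a Borel map
that moves points by less than $\delta_i$, let $\{y_j\}$ be a finite
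$\delta_i$-net in $X_i$, and set $a:=T/20$. If $d(y,y_j)<3a$, let $t_j(y)$ be the
representative of $\theta(y_j)-\theta(y)$ in $(-T/2,T/2)$. Define
$\rho_i:X_i\to X$ by
\[
  \rho_i(y):=\theta(y)+\min_{j:\,d(y,y_j)<3a}
  \Bigl(t_j(y)+\frac{d(y,y_j)^2}{2a}+\frac a2\Bigr).
\]
Since $|t_j(y)|=d(y,y_j)+O(\delta_i)$, the $j$-th term is at least
$(d(y,y_j)-a)^2/(2a)-O(\delta_i)$. Some $j$ has $t_j(y)=-a+O(\delta_i)$. So the
minimum is $O(\delta_i)$, and every minimizing $j$ has $d(y,y_j)=a+o(1)$,
uniformly in $y$.

It follows that, on each ball of radius $a/2$, $\rho_i$ lifts to the minimum of
finitely many functions of the form $\mathrm{const}+d(\cdot,y_j)^2/(2a)$. Hence
$\rho_i$ is Lipschitz and $|\nabla\rho_i|=1+o(1)$ almost everywhere. Weak upper
bounds for the Laplacian pass to minima, so $\Delta\rho_i\le C$ by (G3). Let
$\nu_i$ be the image under $\rho_i$ of the measure $|\nabla\rho_i|^2m_{X_i}$. For
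smooth $\phi\ge0$ on the circle,
\[
  -\int\phi'\,d\nu_i=-\int\langle\nabla(\phi\circ\rho_i),\nabla\rho_i\rangle\,dm_{X_i}
  \le C\int\phi\,d\nu_i.
\]
Thus $\nu_i$ has a density $h_i$ with $e^{-Cs}h_i(s)$ non-increasing, and the
level sets of $\rho_i$ are null. In particular
$h_i(s)\le e^{C\eps}\nu_i([s-\eps,s])/\eps$ for small $\eps$. Since $\nu_i$
converges weakly to $h\,ds$, we get $h_i\le h+o(1)$ uniformly. Consequently
$\TV(\phi\circ\rho_i)\le\int|\phi'|\,(h+o(1))\,ds$ for every smooth $\phi$. By
approximation, the preimage of a finite union of arcs has perimeter at most the
sum of $h+o(1)$ over the endpoints.

Identify the circle with $[0,T)$ so that $h(0)=\min h$, and use the sweepout of
Section~\ref{subsec:poly}. A set $\{Q>0\}$ has $k\le p$ essential boundary points
in $(0,T)$, and one at $0$ exactly when $k$ is odd. The perimeter of its
preimage is therefore at most $\Omega_p+o(1)$.
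\end{proof}

\section{Noncollapsed Spaces}\label{sec:nc}

In this section we prove Theorems~\ref{thm:rate} and~\ref{thm:weyl}.
Proposition~\ref{prop:scale} is Corollary~\ref{cor:compare} at the wavelength
$p^{-1/n}$. Each theorem then follows from the construction of a matching.

\begin{proposition}\label{prop:scale}
Let $n\ge2$, and let $X,Y\in\mathcal R$ satisfy $V_X(s),V_Y(s)\le C_0s^n$ for all
$s$. Then $\omega_p(X)\le Cp^{1/n}$. Let $0<\eps\le1$ and
$r:=\eps^{n+6}p^{-1/n}$. If there is an $(r,\eps,C_0\eps^{n+7})$-matching from
$X$ to $Y$, then
\[
  \omega_p(Y)\le\omega_p(X)+C\eps\,p^{1/n}.
\]
Here $C$ depends only on $K,N,D,n$ and $C_0$.
\end{proposition}

\begin{proof}
The pair $(\ell,\kappa)$ with $\kappa:=C_0(2\ell)^{n-1}$ is admissible for every
$\ell$. Lemma~\ref{lem:upper} with $\ell=p^{-1/n}$ gives the first claim. For the
second, apply Corollary~\ref{cor:compare} with
\[
  L:=\eps^{-1}p^{-1/n},\qquad \ell:=\eps^{1/(n-1)}p^{-1/n},\qquad
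  \Lambda:=\eps^{-n-4}p^{1/n}.
\]
Then $\sqrt{\Lambda r}=\eps$, and each of $1/L$, $p\kappa$ and $\z@ta/r$, where
$\z@ta:=C_0\eps^{n+7}$, is at most $C\eps p^{1/n}$. Finally,
\[
  \frac{V_Y(L)}{\Lambda\kappa\ell^2}\le\frac{CL^n}{\Lambda\ell^{n+1}}
  =C\eps^{4-(n+1)/(n-1)}\le C\eps.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rate}}

Here constants depend only on $n,K,D,v_0$. Let $\alpha_n$ be the volume of the
unit ball of $\R^n$. Bru\`e, Mondino and Semola \cite[Theorem~1.2]{BMS} bound the
mean deviation of ball volumes from the Euclidean value on each unit ball. After
rescaling and covering, their theorem gives, for every manifold $M$ as in
Theorem~\ref{thm:rate} and $0<\rho\le1$,
\begin{equation}\label{eq:bms}
  \int_M\beta_\rho\,d{\vol}\le C\rho,\qquad
  \beta_\rho(y):=\Bigl|1-\frac{\vol B(y,\rho)}{\alpha_n\rho^n}\Bigr|.
\end{equation}

\begin{lemma}\label{lem:couple}
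Suppose that $M$ and $M'$ lie at Hausdorff distance less than $\delta$ in a
common space, and let $\delta\le\rho\le1$. Then
$|\vol M-\vol M'|\le C(\rho+\delta/\rho)$, and some coupling $\pi$ of the
normalized volumes satisfies $\pi(d>3\rho)\le C(\rho+\delta/\rho)$.
\end{lemma}

\begin{proof}
Let $v(s)$ be the volume of a ball of radius $s$ in the simply connected
$n$-dimensional space form with Ricci curvature $K$. Let $\pi_0$ be the
restriction of $\vol_M\otimes\vol_{M'}$ to $\{d<\rho+2\delta\}$, divided by
$v(\rho+3\delta)$. By Bishop's inequality, its marginals are at most $\vol_M$
and $\vol_{M'}$.

For $x\in M$ and $y\in M'\cap B(x,2\delta)$,
\[
  \vol_{M'}B(x,\rho+2\delta)\ge\vol_{M'}B(y,\rho)\ge\alpha_n\rho^n\bigl(1-\beta_\rho(y)\bigr).
\]
Average over $y$ and integrate over $x$. Balls of radius $2\delta$ centred in one
manifold meet the other in volume between $c\delta^n$ and $C\delta^n$. So
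Fubini's theorem and \eqref{eq:bms} bound the total mass of $\pi_0$ from below by
\[
  \frac{\alpha_n\rho^n}{v(\rho+3\delta)}\,(\vol M-C\rho)\ge\vol M-C(\rho+\delta/\rho).
\]
The same bound holds with $M'$, and the mass is at most each of the two volumes.
This proves the first claim. For the second, divide $\pi_0$ by the larger volume
and complete it to a coupling.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Let $\delta>d_{GH}(M,M')$ and $\eps:=(p^{1/n}\delta)^{1/(2n+14)}$. If $\eps>1/2$,
the bound $W_p\le Cp^{1/n}$ suffices. Otherwise set $r:=\eps^{n+6}p^{-1/n}$ and
$\rho:=\eps r/4$. Then $\delta/\rho=4\eps^{n+7}\le1$ and $\rho\le\eps^{n+7}$. By
Lemma~\ref{lem:couple} and \eqref{eq:ghmatch}, there are
$(r,\eps,C\eps^{n+7})$-matchings in both directions, and
$|\vol M-\vol M'|\le C\eps$. Proposition~\ref{prop:scale} gives
$|\omega_p(M)-\omega_p(M')|\le C\eps p^{1/n}$, and hence the same bound for
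$W_p$. Let $\delta\downarrow d_{GH}(M,M')$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:weyl}}

\begin{lemma}\label{lem:local}
Let $X,Y$ be noncollapsed spaces of dimension $n$ with
$\mathcal H^n(X)=\mathcal H^n(Y)$, and let $\eta,\zeta\in(0,1]$. For all small
enough $r$ there is an $(r,\eta,\zeta)$-matching from $X$ to $Y$.
\end{lemma}

\begin{proof}
Fix a small $\theta>0$. In each space, take finitely many disjoint compact
domains of $(1+\theta)$-bi-Lipschitz charts that cover all but measure $\theta/2$.
Cut their images in $\R^n$ by a grid of cubes of side $s$, and keep the cubes in
which the image has density greater than $1-\theta$. By the Lebesgue density
theorem and inner regularity, the following holds for small $s$. Each space
contains finitely many disjoint compact sets, covering all but measure $\theta$,
and each of these sets is $(1+\theta)$-bi-Lipschitz to a subset of $[0,s]^n$ of
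measure at least $(1-\theta)s^n$. In both spaces the number of sets is
$(1+O(\theta))\mathcal H^n(X)/s^n$.

Pair as many of these sets as possible, and compose the two charts over the
intersection of their images. This gives a compact $Z\subset Y$ with
$m_Y(Z)\ge1-C\theta$, and an injective map $\Phi:Z\to X$ that is
$(1+\theta)^2$-bi-Lipschitz on each of finitely many disjoint compact pieces of
$Z$. Both measures are the same multiple of $\mathcal H^n$, so
$\Phi_\#(m_Y|_Z)\le(1+\theta)^{2n}m_X$. Hence the measure
$(1+\theta)^{-2n}(\Phi,\mathrm{id})_\#(m_Y|_Z)$, of mass at least $1-C\theta$, can
be completed to a coupling $\pi$.

Extend $\Phi$ to $Y$ by composing it with a Borel nearest-point map onto $Z$. If
$y$ is a density point of $Z$, doubling gives $\sup_{B(y,r)}d(\cdot,Z)=o(r)$. The
pieces of $Z$ are at positive distance from each other, so for all small $r$,
\[
  \Phi(B(y,r))\subset B\bigl(\Phi(y),(1+\theta)^3r\bigr).
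\]
By Egorov's theorem, this holds for all small $r$ and all $y\in Z$ outside a set
of measure $\theta$. Choose $\theta$ small in terms of $\eta$ and $\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
Let $\mathbb T$ be a flat $n$-torus of volume $\mathcal H^n(X)$. Choose $K,D,C_0$
so that the hypotheses of Proposition~\ref{prop:scale} on the two spaces hold for
$X$ and $\mathbb T$. Fix $\eps\in(0,1]$. For large $p$, Lemma~\ref{lem:local}
provides the matchings required by that proposition in both directions. Hence
\[
  \limsup_{p\to\infty}p^{-1/n}\,|\omega_p(X)-\omega_p(\mathbb T)|\le C\eps,
\]
with $C$ independent of $\eps$. Let $\eps\to0$ and use the Weyl law for
$\mathbb T$.
\end{proof}

\appendix
\section{Agreement with the Usual Widths on Manifolds}\label{app:def}

Let $M$ be a closed connected manifold of dimension $n\ge2$. The usual widths are
defined with families of mod $2$ boundaries that are continuous in the flat
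topology. The map $E\mapsto\partial E$ is a double cover from the sets of finite
perimeter, with the $L^1$ topology, onto these boundaries. The class of this
cover is the one whose $p$-th power defines $p$-sweepouts \cite{MN21}. So
Definition~\ref{def:width} is the usual definition, except that \cite{MN17,LMN}
also require \emph{no concentration of mass}: the perimeter of $E(\xi)$ inside
$B(y,s)$ must tend to zero with $s$, uniformly in $\xi$ and $y$.

This requirement does not change the infimum. Apply the construction of
Proposition~\ref{prop:round} with $X=Y=M$ and the diagonal coupling, for which
$\inf F_E\le P(E)$. Taking $L$ large, then $\ell$ small with
$\kappa=C\ell^{n-1}$, and then $\Lambda$ large, we obtain a $p$-sweepout whose
largest perimeter exceeds that of $E$ by as little as we wish. Each of its sets
is a Boolean combination of sets from a fixed finite list of sets of finite
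perimeter, and of at most $p$ balls of radius less than $2\ell$. If $2\ell$ is
less than half the injectivity radius, each of these balls has perimeter
$O(s^{n-1})$ inside $B(y,s)$, uniformly. The perimeter measures of the sets in the
list have no atoms. Hence the new sweepout has no concentration of mass.

\end{document}
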